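\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{FoxThm}{Theorem \ref{thm:fox}}
\newtheorem*{KnotThm}{Theorem \ref{thm:knots}}
\newtheorem*{MaxCor}{Corollary \ref{cor:max}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mb}{m_{\bullet}}
\newcommand{\mw}{m_{\circ}}
\newcommand{\db}{\delta_{\bullet}}
\newcommand{\dw}{\delta_{\circ}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\netext}{\operatorname{netext}}

\begin{document}

\title{Fox's conjecture on bridge number and crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}

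\begin{abstract}
We prove Fox's conjecture that a knot with bridge number $b$ has at least $3(b-1)$ crossings, with equality only for connected sums of trefoils, and we prove Murasugi's extension of it to links. We also show that a prime knot other than the trefoil and the figure-eight knot has at least $3b-1$ crossings, which is best possible for every $b\geq 2$. The proofs use Schnyder labelings to construct three height functions at once. We give applications to tunnel number, net extent, and the crossing number of connected sums.
\end{abstract}
\maketitle

\section{Introduction}

Additive invariants are the most dependable way to show that a composite knot is complicated, and crossing number is the most familiar measure of how complicated it is. What is the exact relationship between the two? The basic case is that of the bridge number $b(K)$, since $b(K)-1$ detects the unknot and is additive under connected sum. A connected sum of $n$ trefoils has $3n$ crossings and satisfies $b-1=n$, and Fox conjectured in 1950 that no knot does better. In this paper we prove Fox's conjecture, its extension to links, and a sharper inequality which is optimal for prime knots of every bridge number. This introduction reviews earlier work, states the results, and outlines the method.

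\subsection{Background}

The \defn{bridge number} $b(L)$ of a link $L\subset S^3$ is the least number of local maxima of a height function on $L$. Schubert \cite{Schubert} proved that $b-1$ is additive for knots; see also \cite{Schultens}. Taylor and Tomova \cite{TT} placed $b-1$ at the top of a family of invariants $\netext_x$, $x\geq -2$, called net extents. These detect the unknot, satisfy an additivity formula, and, for large $x$, bound the tunnel number from below.

Whether the \defn{crossing number} $c(L)$ is additive is a well-known open problem. Lackenby \cite{Lackenby} proved that the crossing number of a connected sum is at least $1/152$ of the sum of the crossing numbers. An inequality between $c$ and an additive invariant is therefore useful, since it passes to connected sums with no loss.

Fox's conjecture \cite{Fox} arose from the study of total curvature, whose infimum over a knot type is $2\pi b(K)$ \cite{Milnor}. It asserts that
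\[
c(K)\geq 3(b(K)-1),
\]
with equality only for connected sums of trefoils. Murasugi \cite{Murasugi} formulated the version for links given below and proved it for alternating algebraic links. For arbitrary links, Ohyama's bound on the braid index \cite{Ohyama} gives $c\geq 2(b-1)$. More recently, the Wirtinger number \cite{BKVV} has made it possible to compute bridge numbers for large tables of knots. On the basis of such computations, Blair, Kjuchukova, and Morrison \cite{BKM} conjectured that a prime knot with $b\geq 3$ has at least $3b-1$ crossings. As far as we know, all three conjectures have remained open.

\subsection{The inequalities}

We regard the unknot as the empty connected sum, and we allow trefoils of either handedness. We prove:

\begin{FoxThm}
Let $L$ be a non-split link with $\mu$ components. Then
\[
3(b(L)-1)\leq c(L)+\mu-1.
\]
Equality holds if and only if $L$ is a connected sum of trefoils and Hopf links.
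\end{FoxThm}

For knots we can say more.

\begin{KnotThm}
Suppose that the knot $K$ is not a connected sum of trefoils and at most one figure-eight knot. Then $c(K)\geq 3b(K)-1$.
\end{KnotThm}

This proves the conjecture of Blair, Kjuchukova, and Morrison, and it solves the extremal problem for prime knots exactly.

\begin{MaxCor}
For every $n\geq 5$, the largest bridge number of a prime knot with crossing number $n$ is $\lfloor (n+1)/3\rfloor$.
\end{MaxCor}

\subsection{The method}

Suppose first that the checkerboard graph of a diagram is 3-connected. Such graphs have Schnyder labelings \cite{Schnyder, Felsner}, which are a standard tool in graph drawing, where one often builds three drawings from a labeling and keeps the best. We use a labeling to build three height functions on the link. Each crossing contributes one critical point to two of them and none to the third. Averaging gives $3(b-1)\leq c$, and this is the source of the constant $3$.

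A general diagram is assembled from such polyhedra and from sums of tangles \cite{Conway}. To carry the estimate through this decomposition we attach three numbers to each tangle, in the spirit of the accounting with thick and thin surfaces in \cite{TT}. Finally, for a knot, we show that the orientation forces local cancellations of critical points, and these give the bound $3b-1$. At no stage does it matter which strand passes over at a crossing.

\subsection{Applications to classical invariants}

In Section \ref{sec:classical} we deduce that the tunnel number of a knot, the Heegaard genus of its double branched cover, and all of its net extents are at most $c(K)/3$, and we determine when equality holds. We also obtain
\[
c(K_1\#\cdots\# K_n)\geq 3\sum_{i=1}^n (b(K_i)-1)
\]
for arbitrary knots $K_i$. This gives additivity of crossing number in some cases, although it does not settle the general question.

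\section{Preliminaries}

\subsection{Diagrams and tangles}

Link diagrams lie in $S^2$, are connected, and are checkerboard colored. For a diagram $D$, we write $c(D)$ for its number of crossings, and $\mu(D)$ and $b(D)$ for the number of components and the bridge number of the link it represents. The \defn{checkerboard graph} of $D$ has a vertex in each black face and an edge through each crossing. The 4-valent graph underlying $D$ is the \defn{medial graph} of the checkerboard graph. Interchanging the colors replaces the checkerboard graph by its dual.

A diagram is \defn{prime} if it has at least two crossings and no circle meeting it in two points has crossings on both sides. Equivalently, its checkerboard graph has at least two edges, no loop, and no cut vertex.

\begin{definition}
A \defn{tangle} $T$ is the result of deleting a small open disc around one crossing of a prime diagram. It is a diagram in a disc with four \defn{ends}, which divide the boundary circle into two black \defn{sides} and two white sides. We also write $T$ for the corresponding 1--manifold in a ball. If $T$ has $c(T)$ crossings and $\ell(T)$ closed components, its \defn{weight} is
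\[
\omega(T)=c(T)+\ell(T).
\]
We call $T$ \defn{black} if each of its two arcs joins the two ends of a black side, \defn{white} if each joins the two ends of a white side, and \defn{straight} if each joins opposite ends. Let $\db(T)$ be $1$ if $T$ is black and $0$ otherwise. Define $\dw(T)$ in the same way for white.
\end{definition}

A single crossing is a straight tangle. Given tangles $T_1$ and $T_2$, draw each in a square with its ends at the corners and its black sides horizontal. Their \defn{black sum} is obtained by stacking $T_2$ on top of $T_1$. The \defn{white sum} is defined with the colors interchanged.

By a \defn{polyhedron} we mean the medial graph $G$ of a simple 3-connected plane graph. The dual of such a graph is again simple and 3-connected, so this notion is symmetric in the colors. Every face of $G$ is bounded by an embedded cycle with at least three edges, and two faces of the same color share at most one vertex. A tangle is \defn{polyhedral} if it is obtained from a polyhedron by deleting a disc around one vertex and replacing each other vertex $v$ by a tangle $T_v$.

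\begin{lemma}[Conway, Trakhtenbrot, Tutte \cite{Conway, Trakhtenbrot, Tutte}]\label{lem:decomp}
A tangle with more than one crossing is a black sum of two tangles, a white sum of two tangles, or polyhedral.
\end{lemma}

In terms of checkerboard graphs, this is the statement that a two-terminal network with more than one edge is a series composition, a parallel composition, or the result of substituting networks into a 3-connected graph. We call the smaller tangles the \defn{constituents}. Replacing a tangle inside a prime diagram by a single crossing leaves a prime diagram. Hence the complement in that diagram of a constituent is again a tangle.

\subsection{Schnyder labelings}

The following theorem is due to Schnyder \cite{Schnyder} for triangulations and to Felsner \cite{Felsner} in general. Labels and their indices lie in $\Z/3$.

\begin{theorem}[Schnyder, Felsner]\label{thm:schnyder}
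Let $H$ be a simple 3-connected plane graph, and let $x_1,x_2,x_3$ be vertices in clockwise order on the outer face. Divide the outer angle at each $x_i$ in two by a ray. Then the angles of $H$ can be labeled so that:
\begin{enumerate}
\item the outer angles between the rays at $x_i$ and $x_{i+1}$ all have label $i-1$;
\item around each vertex and each bounded face, the labels read clockwise form a non-empty run of $1$s, a non-empty run of $2$s, and a non-empty run of $3$s;
\item the four angles along each edge carry all three labels, and the repeated label occurs on two consecutive angles.
\end{enumerate}
\end{theorem}

We restate this for the medial graph $G$, whose edges are the angles of $H$. A \defn{corner} is a pair of consecutive edges at a vertex; it has the color of the face in which it lies. The \defn{standard orientation} directs each edge so that the black face is on its right. Then the boundary of every face is a directed cycle, and the edges at a vertex are alternately incoming and outgoing.

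Let $\psi$ be any face of a polyhedron $G$, and \defn{mark} any three of its edges. After interchanging the colors if necessary, $\psi$ is white, and we take it to be the outer face. Let $X_1,X_2,X_3$ be the black faces across the marked edges, in clockwise order. Subdivide the marked edge of $X_i$ by a vertex $p_i$, and call the resulting graph $\widehat G$.

\begin{corollary}\label{cor:labels}
The edges of $\widehat G$ can be labeled so that the following hold.
\begin{enumerate}
\item[(S1)] On the boundary of each face, each label occupies a non-empty interval. In the direction of the standard orientation, the label goes up by one at each change along a black face, and goes down by one at each change along a white face other than $\psi$.
\item[(S2)] All three labels occur at each 4-valent vertex, and the repeated label lies on the two edges of a corner, called the \defn{doubled corner}.
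\item[(S3)] Along $\psi$ the label changes only at the vertices $p_i$, and the edges at $p_i$ have labels $i+1$ and $i-1$. All other edges of $X_i$ have label $i$.
\end{enumerate}
\end{corollary}

\begin{proof}
Only the last sentence is not a direct translation of Theorem \ref{thm:schnyder}. At each endpoint of the marked edge of $X_i$, the doubled corner lies in $\psi$, so the label changes along $X_i$ there. By (S1), the labels $i+1$ and $i-1$ therefore occupy just one edge of $X_i$ each.
\end{proof}

Given such a labeling, let $R_i$ be the set of edges with label $i$.

\section{Height functions on tangles}

\subsection{Three invariants}

Let $Q=[0,1]^2\times[-1,1]$. We draw diagrams in the square $[0,1]^2\times\{0\}$ and use the second coordinate as height.

\begin{definition}
Identify the disc of a tangle $T$ with the square, preserving orientation, so that $j$ ends lie on the bottom edge and $4-j$ on the top edge. A \defn{$j$-position} of $T$ is a 1--manifold in $Q$, isotopic to $T$ relative to $\partial Q$, on which height is a Morse function. A $2$-position is black or white according to the color of the side between its two bottom ends.

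Let $a(T)$, $\mb(T)$, and $\mw(T)$ be the least number of local maxima in, respectively, a $0$-position, a black $2$-position, and a white $2$-position of $T$.
\end{definition}

In a $j$-position, the number of maxima minus the number of minima is $j-2$. All three invariants vanish for a single crossing. The next proof uses the familiar device of moving the point at infinity in the level spheres; compare \cite{Schubert, Schultens}.

\begin{lemma}\label{lem:positions}
For every identification of the disc with the square, the least number of critical points in a $j$-position of $T$ is
\[
\begin{array}{ll}
2a(T)+2 & \text{if } j=0 \text{ or } 4,\\
2a(T)+1 & \text{if } j=1 \text{ or } 3,\\
2\mb(T) \text{ or } 2\mw(T), \text{ according to color,} & \text{if } j=2.
\end{array}
\]
Furthermore, $\mb(T)$ and $\mw(T)$ each equal $a(T)$ or $a(T)+1$.
\end{lemma}

\begin{proof}
A half turn of the square carries $j$-positions to $(4-j)$-positions, and it interchanges the two identifications of each color when $j=2$. It remains to consider $j=0$ and $j=1$.

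Inserting a braid just below the top of $Q$ creates no critical points. When $j=0$, such braids realize every mapping class of $\partial Q$ with its four marked points. When $j=1$, they realize every mapping class that fixes the bottom point. Hence the least number of critical points depends only on the oriented homeomorphism type of the pair $(Q,T)$, together with the choice of bottom end when $j=1$. This settles the case $j=0$.

Bending the bottom end of a $1$-position around to the top adds one minimum, so a $1$-position has at least $2a(T)+1$ critical points. Conversely, take a $0$-position with $2a(T)+2$ critical points, and choose any end $x$. Regard this position as lying in a ball $B\subset S^3$ bounded by a level sphere of the standard height function, with all four ends descending from $\partial B$. The strand starting at $x$ descends along an arc $\sigma$ to a local minimum. Push this minimum down to the lowest point of $B$, along a descending arc which otherwise misses $T$. Now delete a thin neighborhood of $\sigma$. This removes only a collar of one end of $T$, so it does not change the homeomorphism type of the pair. What remains of $B$ is a stack of level discs, in which the end $x$ leaves through the bottom and the other three leave through the top. This is a $1$-position with $2a(T)+1$ critical points.

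Finally, bending down the leftmost or the rightmost top end of a $1$-position gives a $2$-position of either color, with one more critical point. Bending down a top end of a $2$-position gives a $3$-position, again with one more critical point. The last statement follows.
\end{proof}

\begin{lemma}\label{lem:gluing}
Let $T_1$ and $T_2$ be tangles.
\begin{enumerate}
\item If a diagram $D$ is the union of $T_1$ and $T_2$ along their boundary circles, then
\[
b(D)-1\leq a(T_1)+a(T_2)+1.
\]
\item If $T$ is the black sum of $T_1$ and $T_2$, then
\[
\begin{array}{rcl}
\mb(T)&\leq& \mb(T_1)+\mb(T_2),\\
a(T)&\leq& \min\big(a(T_1)+\mb(T_2),\ \mb(T_1)+a(T_2)\big),\\
\mw(T)&\leq& a(T_1)+a(T_2)+1.
\end{array}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the positions given by Lemma \ref{lem:positions}. For (1), put a $4$-position of $T_2$ on top of a $0$-position of $T_1$.

For the first inequality of (2), stack black $2$-positions. For the second, take a $0$-position of $T_1$ in which the two ends to be joined are in the middle, and put a black $2$-position of $T_2$ above them. The roles of $T_1$ and $T_2$ can be reversed. For the third, take a $1$-position of $T_1$ whose bottom end is its lower left end. Above it put a $3$-position of $T_2$ whose top end is its upper right end. Both joining strands then run upward from $T_1$ to $T_2$. The result is a $2$-position of $T$ whose bottom ends are its two left ends, and these bound a white side.
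\end{proof}

\begin{remark}
In the language of \cite{TT}, the number $a(T)$ is the extent of a minimal bridge sphere for $T$ minus the extent of the boundary sphere. The right side of (1) is the net extent of a multiple bridge surface with one four-punctured thin sphere.
\end{remark}

\subsection{Height functions from sets of edges}

Let $\Gamma$ be a checkerboard colored plane graph whose vertices have valence $2$ or $4$ and whose faces are bounded by embedded cycles. Give it the standard orientation.

\begin{definition}
Let $R$ be a set of edges of $\Gamma$. A \defn{pole} of $R$ is either a 2-valent vertex with exactly one edge in $R$, or a 4-valent vertex whose edges in $R$ are exactly an opposite pair. The set $R$ is \defn{admissible} if:
\begin{itemize}
\item it meets the boundary of each face in a non-empty proper interval;
\item it contains one, two, or three of the edges at each 4-valent vertex;
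\item it has exactly two poles, and both lie on the outer face.
\end{itemize}
Suppose that a tangle $T_v$ is assigned to each 4-valent vertex $v$ which is not a pole. Define
\[
\cost_v(R)=
\begin{cases}
2a(T_v)+1 & \text{if $R$ contains one or three edges at $v$,}\\
2\mb(T_v) & \text{if the edges of $R$ at $v$ form a white corner,}\\
2\mw(T_v) & \text{if the edges of $R$ at $v$ form a black corner,}
\end{cases}
\]
and let $\cost(R)$ be the sum of these numbers.
\end{definition}

\begin{lemma}\label{lem:upward}
If $R$ is admissible, then $\Gamma$ can be redrawn, with the same plane embedding, so that height is monotone on each edge and the poles are the lowest and highest points. Moreover, the tangles $T_v$ can be inserted so that, apart from the poles, there are exactly $\cost(R)$ critical points.
\end{lemma}

\begin{proof}
Reverse the standard orientation on the edges of $R$. Call a corner \emph{extremal} if its two edges now both point in or both point out. This happens precisely when exactly one of them is in $R$, so each face has two extremal corners. Each pole is a source or a sink. Every other vertex has exactly two corners which are not extremal.

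The new orientation has no directed cycle, by a standard count (compare \cite{FOR}). Suppose there were one. It bounds a disc in the plane, and this disc contains no pole. Let the disc have $V$ vertices, $E$ edges, and $F$ faces. An interior vertex with $d$ edges has $d-2$ extremal corners. A boundary vertex with $d$ edges in the disc has $d-1$ corners in the disc. An odd number of these, hence exactly one, is not extremal, so again $d-2$ are extremal. Thus $2F=2E-2V$, contradicting $V-E+F=1$.

Therefore one pole is the only source and the other is the only sink. An acyclic plane graph with a single source and a single sink, both on the outer face, has a drawing with the same embedding in which every edge goes strictly upward \cite{Kelly, DT}.

Put a small box around each 4-valent vertex $v$ which is not a pole, with the incoming edges entering through the bottom and the outgoing edges leaving through the top. If $R$ has one or three edges at $v$, then one or three edges are incoming. If the edges of $R$ at $v$ form a white corner, then the black corners are extremal, so the incoming edges form a black corner. The same holds with the colors interchanged. Lemma \ref{lem:positions} now provides a position of $T_v$ in the box with $\cost_v(R)$ critical points.
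\end{proof}

\section{The inequality for tangles and links}

The following theorem is the form of Fox's inequality that can be proved by induction.

\begin{theorem}\label{thm:tangles}
Every tangle $T$ satisfies:
\begin{enumerate}
\item $3a(T)+1\leq \omega(T)$, and $3a(T)+2\leq\omega(T)$ if $c(T)\geq 2$;
\item $3\mb(T)\leq \omega(T)+\db(T)$ and $3\mw(T)\leq\omega(T)+\dw(T)$;
\item $a(T)+\mb(T)+\mw(T)+1\leq\omega(T)$.
\end{enumerate}
\end{theorem}

\begin{proof}
All three statements hold for a single crossing. If $c(T)\geq 2$, then adding the inequalities in (1) and (2) gives
\[
3\big(a(T)+\mb(T)+\mw(T)\big)+2\leq 3\omega(T)+1,
\]
which implies (3). It therefore suffices to prove (1) and (2) when $c(T)\geq 2$, assuming the theorem for the constituents of $T$. By Lemma \ref{lem:decomp} and the symmetry between the colors, there are two cases.

\medskip
\textbf{Case 1:} $T$ is the black sum of $T_1$ and $T_2$.

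The tangle $T$ is black exactly when at least one $T_i$ is black. The sum creates a closed component exactly when both are black. Hence
\[
\omega(T_1)+\db(T_1)+\omega(T_2)+\db(T_2)=\omega(T)+\db(T).
\]
By induction and Lemma \ref{lem:gluing},
\begin{equation}\label{eq:sum}
3\mb(T)\leq 3\mb(T_1)+3\mb(T_2)\leq\omega(T)+\db(T).
\end{equation}

Lemma \ref{lem:gluing} also gives $3\mw(T)\leq 3a(T_1)+3a(T_2)+3$. If some $T_i$ has at least two crossings, the right side is at most $\omega(T_1)+\omega(T_2)\leq\omega(T)$. If both are single crossings, then $T$ is white and the right side is $3=\omega(T)+\dw(T)$. This proves (2).

If $\mb(T_i)=a(T_i)$ for some $i$, then $a(T)\leq a(T_1)+a(T_2)$, and so
\[
3a(T)+2\leq\omega(T_1)+\omega(T_2)\leq\omega(T).
\]
Otherwise $\mb(T_1)=a(T_1)+1$, so that $a(T)+1\leq \mb(T_1)+\mb(T_2)$. Then \eqref{eq:sum} gives $3a(T)+3\leq\omega(T)+1$. This proves (1).

\medskip
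\textbf{Case 2:} $T$ is polyhedral.

Let $G$ be the polyhedron and $v_0$ the deleted vertex. Let $\psi$ and $\phi$ be the white faces at $v_0$. Mark the two edges of $\psi$ at $v_0$ and any third edge of $\psi$, and apply Corollary \ref{cor:labels}. Number the faces $X_i$ so that $X_1$ and $X_2$ are the black faces at $v_0$.

For $i=1,2$, let $\eta_i$ be the edge at $v_0$ between $X_i$ and $\phi$, and let $v_i$ be its other endpoint. Since every face has at least three edges, $v_1\neq v_2$, and $v_i$ is not an endpoint of the marked edge of $X_i$. By (S3), both edges of $X_i$ at $v_i$ have label $i$, so the doubled corner at $v_i$ is black. By (S2), the edge of $\phi$ at $v_i$ other than $\eta_i$ does not have label $i$. It follows from (S1) that all edges of $\phi$ other than $\eta_1$ and $\eta_2$ have label $3$.

Contract the two edges joining $v_0$ to $p_1$ and $p_2$, both of which have label $3$. In the resulting graph $\Gamma$, let $\xi_i$ be the edge at $v_0$ between $X_i$ and $\psi$. The edges $\xi_1,\eta_1,\eta_2,\xi_2$ occur in this cyclic order at $v_0$ and have labels $2,1,2,1$. Every face of $\Gamma$ still contains the labels $1$ and $2$. Thus $R_1$ and $R_2$ are admissible in $\Gamma$, each with poles $v_0$ and $p_3$. Apply Lemma \ref{lem:upward} and cut off $v_0$. We obtain a $0$-position or a $4$-position of $T$, with one further critical point at $p_3$. So
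\begin{equation}\label{eq:12}
2a(T)+2\leq \cost(R_i)+1 \qquad (i=1,2).
\end{equation}

Next, split $v_0$ into two 2-valent vertices $q_1$ and $q_2$, where $q_i$ joins $\xi_i$ to $\eta_i$. This merges $\phi$ and $\psi$ into a single outer face. Let $R_3'=R_3\cup\{\eta_1,\eta_2\}$. This set contains every edge of $\phi$ and no edge of $\psi$. It meets $X_1$ in $\eta_1$ and $X_2$ in $\eta_2$, and it meets every other face in the interval with label $3$. At $v_1$ and at $v_2$ it consists of the corner in $\phi$. Hence $R_3'$ is admissible, with poles $q_1$ and $q_2$. Applying Lemma \ref{lem:upward} and cutting off both poles gives a black $2$-position of $T$. So
\begin{equation}\label{eq:3}
2\mb(T)\leq\cost(R_3').
\end{equation}

We add up the costs of $R_1$, $R_2$, and $R_3'$ at each vertex, using (3) for the constituents. At a vertex $v$ other than $v_0,v_1,v_2$, two of the sets contain one edge each and the third contains a corner. Since $a\leq \min(\mb,\mw)$, the total cost at $v$ is at most
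\[
2\big(2a(T_v)+1\big)+2\max\big(\mb(T_v),\mw(T_v)\big)\leq 2\omega(T_v).
\]
At $v=v_1$ or $v_2$, one set contains a single edge, one contains a black corner, and one contains a white corner. The total cost there is
\[
2a(T_v)+1+2\mw(T_v)+2\mb(T_v)\leq 2\omega(T_v)-1.
\]
Also $\sum_v\omega(T_v)\leq\omega(T)$. Adding \eqref{eq:12} and \eqref{eq:3} gives $4a(T)+4+2\mb(T)\leq 2\omega(T)$, that is,
\[
2a(T)+\mb(T)+2\leq\omega(T).
\]
Since $a(T)\leq\mb(T)\leq a(T)+1$, we conclude that $3a(T)+2\leq\omega(T)$ and $3\mb(T)\leq\omega(T)$. Interchanging the colors gives $3\mw(T)\leq\omega(T)$.
\end{proof}

To pass to links, define the \defn{excess} of a diagram by
\[
\Delta(D)=c(D)+\mu(D)-1-3(b(D)-1).
\]
If $D$ is a connected sum of diagrams $D_1$ and $D_2$, then $c$ and $\mu-1$ add. We also have $b(D)\leq b(D_1)+b(D_2)-1$, by joining a maximum of one link to a minimum of the other. Hence
\begin{equation}\label{eq:excess}
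\Delta(D)\geq\Delta(D_1)+\Delta(D_2).
\end{equation}

\begin{corollary}\label{cor:links}
Every diagram $D$ has $\Delta(D)\geq 0$. If $D$ is prime, $c(D)\geq 3$, and $\mu(D)\geq 2$, then $\Delta(D)\geq 1$.
\end{corollary}

\begin{proof}
A diagram with at most one crossing represents the unknot and has $\Delta\geq 0$. By \eqref{eq:excess} we may therefore assume that $D$ is prime. Choose a crossing, between two different components if $\mu(D)\geq 2$, and let $T$ be the complementary tangle. By Lemma \ref{lem:gluing}, $b(D)-1\leq a(T)+1$.

If $c(D)=2$, then $a(T)=0$ and $\mu(D)=2$, so $\Delta(D)\geq 0$. If $c(D)\geq 3$, then Theorem \ref{thm:tangles} gives
\[
3(b(D)-1)\leq \omega(T)+1=c(D)+\ell(T).
\]
Here $\ell(T)=0$ if $\mu(D)=1$, and $\ell(T)=\mu(D)-2$ otherwise.
\end{proof}

\section{The inequality for knots}

In this section $D$ is a diagram of a knot $K$. No tangle in $D$ has a closed component, so $\omega=c$ for all of them. The main step is to improve the three height functions on a polyhedron.

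\begin{proposition}\label{prop:poly}
Suppose that the knot diagram $D$ is obtained from a polyhedron $G$ by replacing every vertex $v$ by a tangle $T_v$ with $c(T_v)\leq 3a(T_v)+2$. Then $\Delta(D)\geq 2$.
\end{proposition}

\begin{proof}
Call a vertex $v$ straight, black, or white according to the type of $T_v$. Call it \defn{turning} if it is black or white. The knot runs once along each edge of $G$. It passes straight through a straight vertex, and it follows the two corners of the vertex's own color at a turning vertex.

By Theorem \ref{thm:tangles}(2) and the hypothesis, $\mb(T_v)=a(T_v)$ unless $v$ is black, and $\mw(T_v)=a(T_v)$ unless $v$ is white. So $\cost_v(R)$ is at most $2a(T_v)$ plus the \defn{charge} of $R$ at $v$, which we define to be
\begin{itemize}
\item $1$, if $R$ contains one or three edges at $v$;
\item $2$, if $v$ is turning and the edges of $R$ at $v$ form a corner whose color is not that of $v$;
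\item $0$, otherwise.
\end{itemize}

Take a labeling as in Corollary \ref{cor:labels}. The face $\psi$ and its marked edges will be chosen at the end. Each $R_i$ is admissible in $\widehat G$, with poles $p_{i+1}$ and $p_{i-1}$. By Lemma \ref{lem:upward}, $2b(D)\leq 2+\cost(R_i)$.

Call a turning vertex \defn{good} if its doubled corner has the color of the vertex, and let $g$ be the number of good vertices. The total charge of $R_1,R_2,R_3$ at $v$ is $2$ if $v$ is straight or good, and $4$ otherwise. By Theorem \ref{thm:tangles}(1), the quantity $2c(T_v)-6a(T_v)$ is at least $2$, and it is at least $4$ if $v$ is turning. Summing over the three sets gives
\[
6b(D)\leq 6+2c(D)-2g.
\]
If we can change the sets $R_i$ to admissible sets with the same poles and with total charge smaller by $2s$, then the same computation gives
\begin{equation}\label{eq:gain}
\Delta(D)\geq g+s.
\end{equation}

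A \defn{half-edge} is an edge of $G$ together with one of its endpoints $v$. It inherits a label from $\widehat G$. We define its \defn{partner}, an adjacent half-edge at $v$ with a different label, as follows.
\begin{itemize}
\item If $v$ is straight, the partner is the unique adjacent half-edge whose label is not the repeated label at $v$.
\item If $v$ is turning, the partner is the half-edge joined to the given one by an arc of $T_v$, provided that their labels differ.
\end{itemize}
The only half-edges without partners are the two in the doubled corner of each good vertex. The \defn{color} of a half-edge with a partner is the color of the corner they form. An edge of $G$ is a \defn{switch} if both of its half-edges have partners and their colors differ.

\medskip
\textbf{Claim 1:} No edge of $\psi$ is a switch. If there is a switch, we can achieve $s=1$ in \eqref{eq:gain}. If all vertices are straight and there are two switches which are not consecutive along $K$, we can achieve $s=2$.

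At a vertex of $\psi$ the doubled corner lies in $\psi$. So a half-edge on $\psi$ which has a partner is black. This proves the first statement. In particular, a switch is not a marked edge.

Let $e$ be a switch with label $k$, directed from $u$ to $v$ by the standard orientation. Suppose that its half-edge at $v$ is black. The partner at $v$ then follows $e$ along a black face, and the partner at $u$ precedes $e$ along a white face other than $\psi$. By (S1), both partners have label $k+1$. If instead the half-edge at $v$ is white, both partners have label $k-1$. Let $i$ be their common label, and add $e$ to $R_i$.

In each of its two faces, $e$ is adjacent to the interval with label $i$, and the third label is still present. So $R_i\cup\{e\}$ meets every face in a non-empty proper interval. At each endpoint of $e$ there are three possibilities.
\begin{itemize}
\item The vertex is straight. Then $R_i$ grows from one edge to a corner, and the charge drops from $1$ to $0$.
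\item The vertex is turning and $i$ is not its repeated label. Then $R_i$ grows from one edge to a corner of the vertex's own color, and the charge drops from $1$ to $0$.
\item The vertex is turning and $i$ is its repeated label. Then the vertex is not good, $R_i$ grows from the doubled corner to three edges, and the charge drops from $2$ to $1$.
\end{itemize}
Thus $R_i\cup\{e\}$ is admissible with the same poles, and its charge is smaller by $2$.

Now suppose that all vertices are straight, and that $e$ and $e'$ are switches which are not consecutive along $K$. If they are added to different sets, the two changes are independent. Suppose that both are added to $R_i$. At a common vertex they would have the same partner, namely the unique edge there with label $i$. They would then be opposite, and hence consecutive along $K$. So they have no common vertex, and the drops in charge occur at four different vertices. In a face containing both, $e$ and $e'$ are the two extreme edges of the interval complementary to $R_i$. They do not fill that interval, since they are not adjacent. Hence $R_i\cup\{e,e'\}$ is admissible. This proves Claim 1.

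\medskip
Orient $K$. Give each half-edge with a partner a \defn{sign}. The sign is positive if the half-edge is black and $K$ agrees with the standard orientation on it, or if it is white and $K$ disagrees. Otherwise the sign is negative. Call a corner at a straight vertex \defn{incoherent} if $K$ enters the vertex along both of its edges or leaves along both. At each straight vertex, the two corners of one color are incoherent.

\medskip
\textbf{Claim 2:} As we travel along $K$ through half-edges which have signs, the sign changes only in the middle of a switch. If $\psi$ contains an incoherent corner, the two half-edges of that corner have opposite signs.

At a straight vertex, the half-edges of the doubled corner have one color, and the other two half-edges have the other color. So opposite half-edges have different colors. They are both incoming or both outgoing in the standard orientation, so $K$ agrees with that orientation on exactly one of them. Their signs are therefore equal. At a turning vertex, two half-edges which are partners have the same color. The standard orientation passes coherently around their corner, as does $K$, so their signs are also equal. The two halves of an edge have different signs exactly when they have different colors.

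Finally, the two half-edges of an incoherent corner in $\psi$ are both black, and $K$ agrees with the standard orientation on exactly one of them. This proves Claim 2.

\medskip
We now choose $\psi$. It may have either color, since we are free to interchange the colors afterwards.

\medskip
\textbf{Case 1:} Every vertex is straight.

Let $\psi$ be a face containing an incoherent corner, with edges $e_+$ and $e_-$, and mark any three edges of $\psi$. Neither $e_+$ nor $e_-$ is a switch, and their signs are opposite. Every half-edge has a sign, so each of the two arcs of $K$ between $e_+$ and $e_-$ contains a switch. These two switches are not consecutive along $K$. By Claim 1 and \eqref{eq:gain}, $\Delta(D)\geq 2$.

\medskip
\textbf{Case 2:} There is a turning vertex $u$.

Let $X$ be a face at $u$ with the same color as $u$. By (S3), the doubled corner at $u$ lies in $X$, so that $u$ is good, in each of two situations: if $\psi=X$, or if $\psi$ meets $X$ in a marked edge which does not end at $u$.

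Suppose first that $X$ has no straight vertex. Choose an edge $e$ of $X$ whose endpoints are different from $u$. If one of them has the color of $X$, take $\psi=X$. Otherwise let $\psi$ be the face across $e$, which has the color of both endpoints. In either case $g\geq 2$, and we are done.

Suppose now that $X$ has a straight vertex $v$. If the corner of $X$ at $v$ is incoherent, take $\psi=X$. Otherwise choose an edge $e$ of $X$ at $v$ which does not end at $u$, let $\psi$ be the face across $e$, and include $e$ among the marked edges. In either case $u$ is good and $\psi$ contains an incoherent corner at $v$. If $g\geq 2$, we are done.

If $g=1$, the only half-edges without signs are the two adjoining one arc of $T_u$. Deleting that arc and those two half-edges from $K$ leaves an arc on which every half-edge has a sign. Both signs occur, by Claim 2, so there is a switch. By Claim 1 and \eqref{eq:gain}, $\Delta(D)\geq 2$.
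\end{proof}

\begin{theorem}\label{thm:primediagram}
If $D$ is a prime diagram of a knot and $c(D)\geq 5$, then $\Delta(D)\geq 2$.
\end{theorem}

\begin{proof}
Start with the complement of one crossing of $D$, and pass repeatedly to a constituent with at least three crossings. We arrive at a tangle $T$ with $c(T)\geq 3$ whose constituents each have at most two crossings. Let $T'$ be the complementary tangle. By Lemma \ref{lem:gluing}(1),
\begin{equation}\label{eq:twosides}
\Delta(D)\geq \big(c(T)-3a(T)\big)+\big(c(T')-3a(T')\big)-3.
\end{equation}

Suppose that $T$ is a sum of $T_1$ and $T_2$, say a black sum. Since $T$ has no closed component, one summand, say $T_2$, is not black. Theorem \ref{thm:tangles} gives $a(T_1)=0$ and $\mb(T_2)=0$, so $a(T)=0$ by Lemma \ref{lem:gluing}(2). If $c(T)=4$, the two bracketed terms in \eqref{eq:twosides} are at least $4$ and $1$. If $c(T)=3$, then $c(T')\geq 2$, and they are at least $3$ and $2$. Either way $\Delta(D)\geq 2$.

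Suppose that $T$ is polyhedral. Then $c(T)-3a(T)\geq 2$. If $c(T')-3a(T')\geq 3$, we are done by \eqref{eq:twosides}. Otherwise $D$ is obtained from the polyhedron of $T$ by inserting $T'$ at the deleted vertex and tangles with at most two crossings at the other vertices. Proposition \ref{prop:poly} then applies.
\end{proof}

\section{On some classical invariants}\label{sec:classical}

A minimal diagram $D$ of a non-split link is connected. Cutting along circles that meet it in two points expresses it as a connected sum of prime diagrams $D_1,\dots,D_k$. Each $D_j$ is a minimal diagram of its own link, since otherwise we could reduce $c(D)$. By \eqref{eq:excess} and Corollary \ref{cor:links},
\begin{equation}\label{eq:factors}
\Delta(D)\geq\sum_{j=1}^k\Delta(D_j), \qquad \Delta(D_j)\geq 0.
\end{equation}

\begin{theorem}\label{thm:knots}
Suppose that the knot $K$ is not a connected sum of trefoils and at most one figure-eight knot. Then $c(K)\geq 3b(K)-1$.
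\end{theorem}

\begin{proof}
Let $D$ be a minimal diagram of $K$. A factor $D_j$ with at most four crossings represents a trefoil, with $\Delta(D_j)=0$, or the figure-eight knot, with $\Delta(D_j)=1$. Every other factor has $\Delta(D_j)\geq 2$, by Theorem \ref{thm:primediagram}. The hypothesis and \eqref{eq:factors} give $\Delta(D)\geq 2$, which is the desired inequality.
\end{proof}

\begin{theorem}\label{thm:fox}
Let $L$ be a non-split link with $\mu$ components. Then
\[
3(b(L)-1)\leq c(L)+\mu-1.
\]
Equality holds if and only if $L$ is a connected sum of trefoils and Hopf links.
\end{theorem}

\begin{proof}
The inequality is Corollary \ref{cor:links}, applied to a minimal diagram $D$. If equality holds, then every factor has $\Delta(D_j)=0$. If $\mu(D_j)\geq 2$, then $D_j$ has two crossings by Corollary \ref{cor:links}, so it represents a Hopf link. If $\mu(D_j)=1$, then it represents a trefoil, as in the previous proof.

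Conversely, let $L$ be a connected sum of $r$ trefoils and $h$ Hopf links. Then $c(L)+\mu-1\leq 3r+3h$. The double branched cover of $L$ is a connected sum of $r+h$ lens spaces with non-trivial fundamental groups, so its Heegaard genus is at least $r+h$ by Grushko's theorem. A minimal bridge sphere lifts to a Heegaard surface of genus $b(L)-1$. Thus $b(L)-1\geq r+h$, and equality holds.
\end{proof}

\begin{corollary}\label{cor:max}
For every $n\geq 5$, the largest bridge number of a prime knot with crossing number $n$ is $\lfloor (n+1)/3\rfloor$.
\end{corollary}

\begin{proof}
The upper bound is Theorem \ref{thm:knots}. For the lower bound, write $n=3r-1+k$ with $r\geq 2$ and $k\in\{0,1,2\}$. Consider the alternating pretzel diagram with one column of two crossings, $r-1$ columns of three crossings, and $k$ columns of one crossing. It represents a knot, because exactly one column is even. The diagram is prime and alternating, so the knot is prime \cite{Menasco} and has crossing number $n$ \cite{Kauffman, MurasugiJones, Thistlethwaite}. If $r=2$, it is a 2-bridge knot. If $r\geq 3$, it is a Montesinos knot with $r$ non-integral rational tangles, so its bridge number is $r$ \cite{BZ}.
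\end{proof}

Let $t(K)$ denote the tunnel number of $K$, and let $g(\Sigma_2(K))$ denote the Heegaard genus of its double branched cover.

\begin{corollary}
For every knot $K$ and every $x\geq -2$, each of the numbers
\[
t(K),\qquad g(\Sigma_2(K)),\qquad \netext_x(S^3,K)
\]
is at most $c(K)/3$. For each of them, equality holds if and only if $K$ is a connected sum of trefoils.
\end{corollary}

\begin{proof}
Each number is at most $b(K)-1$, so Theorem \ref{thm:fox} gives the inequality and shows that equality is possible only for sums of trefoils. For a sum of $r$ trefoils, each number is at least $r$. For tunnel number this is \cite{SS}. For Heegaard genus it was noted in the proof of Theorem \ref{thm:fox}. For net extent it follows from the additivity and unknot detection theorems of \cite{TT}.
\end{proof}

\begin{corollary}
For any knots $K_1,\dots,K_n$,
\[
c(K_1\#\cdots\# K_n)\geq 3\sum_{i=1}^n(b(K_i)-1).
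\]
If some $K_i$ is prime and is neither a trefoil nor the figure-eight knot, the right side can be increased by $2$. In particular, if $J$ is prime with $c(J)=3b(J)-1$, and $J'$ is any connected sum of trefoils, then $c(J\# J')=c(J)+c(J')$.
\end{corollary}

\begin{proof}
The first two statements follow from Theorems \ref{thm:fox} and \ref{thm:knots}, the additivity of $b-1$, and the uniqueness of prime factorization. If $J'$ has $r$ summands, they give
\[
c(J\# J')\geq 3(b(J)-1)+3r+2=c(J)+c(J').
\]
The reverse inequality always holds.
\end{proof}

\end{document}
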